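# TOPOLOGICAL HYPERSURFACES WITH STEIN COMPLEMENTS

Claude

*Autonomous unpublished manuscript*

**Contents**

Introduction
1. Splitting a complex manifold into two Stein open sets
2. Stein domains built from small handles
3. Folding a wall
4. Passage to the limit

Appendix: Results used from the literature
References

## Abstract

We prove that $\mathbb{CP}^2$ contains a locally flat topological three-sphere whose two complementary components are both Stein. For smooth hypersurfaces, the existence of a splitting of $\mathbb{CP}^2$ into two Stein open sets is the Levi-flat problem; our result settles its topological version. More generally, every compact complex manifold of dimension $n\ge2$ contains a locally flat hypersurface with Stein complement. For $n\ge3$ we determine which smooth separating hypersurfaces are topologically isotopic to one.

## Introduction

A smooth closed real hypersurface in $\mathbb{CP}^n$ is Levi-flat precisely when it is pseudoconvex from both sides. By Takeuchi's solution of the Levi problem [T], this means that its complement is Stein. For $n\ge3$ there are no Levi-flat hypersurfaces which are real analytic (Lins Neto [LN]), smooth (Siu [Si]) or Lipschitz (Cao and Shaw [CS]). Ohsawa [O] excluded real analytic Levi-flat hypersurfaces with Stein complement in all compact Kähler manifolds of dimension at least three. The case of $\mathbb{CP}^2$ is a long-standing problem.

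The question *whether $\mathbb{CP}^2$ can be split into two Stein open sets along a three-manifold* makes sense without any smoothness. The closest result known to us is due to Gompf [Go2], who recalls the question and splits $\mathbb{CP}^2$ into two Stein open sets along a thick region homeomorphic to $S^3\times[0,1]$. We show that a single locally flat $S^3$ suffices (Corollary 1.2). Our construction works in every compact complex manifold (Theorem 1.1), so the nonexistence theorems above fail for locally flat topological hypersurfaces with Stein complement. We make no claim about the smooth problem in $\mathbb{CP}^2$.

We start from the method of Forstnerič [F]. A real surface in a complex surface whose Lai indices are nonpositive acquires regular Stein neighborhoods after a $\mathcal C^0$-small isotopy. The indices can be lowered by connected sums with small totally real tori or with Weinstein's immersed spheres. Since these operations are small, they can be repeated on finer and finer scales. We fold a hypersurface so that both of its sides are built from small handles of index at most $n$, make both sides Stein by a small isotopy, and repeat the process in the remaining gap. In dimension two each connected sum has its own role: the tori make the limit a manifold, and the spheres make it locally flat.

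We use the method in its version for handles, which is due to Eliashberg [E]. The application of the two connected sums to towers of Stein handles is Gompf's [Go1, Go2], and the alternation of the two kinds of stages comes from Freedman and Quinn [FQ]. The folding is a higher dimensional relative of Osgood's construction of a Jordan curve of positive area.

## 1. Splitting a complex manifold into two Stein open sets.

Throughout, $X$ is a compact connected complex manifold of dimension $n\ge2$. An *$n$-handlebody* is a compact smooth manifold built from handles of index at most $n$. A topological hypersurface $\Sigma\subset X$ is *locally flat* if the pair $(X,\Sigma)$ is locally homeomorphic to $(\mathbb R^{2n},\mathbb R^{2n-1})$ along $\Sigma$.

**1.1 Theorem.** *Let $M\subset X$ be a smooth closed connected real hypersurface which divides $X$ into two $n$-handlebodies. Then there is a locally flat topological embedding $f\colon M\to X$ such that $X\setminus f(M)$ has exactly two components, both Stein. The map $f$ is a uniform limit of smooth embeddings isotopic to the inclusion.*

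The proof occupies sections 2–4. A round sphere in $\mathbb C^2$ divides $\mathbb{CP}^2$ into a ball and a tubular neighborhood of a line, and the latter consists of a 0-handle and a 2-handle. Hence we obtain

**1.2 Corollary.** *There is a locally flat topological three-sphere $\Sigma\subset\mathbb{CP}^2$ whose complement is the disjoint union of two connected Stein open sets.*

On any $X$, take a self-indexing Morse function with one minimum and one maximum. Its level $n+\frac12$ satisfies the hypothesis of Theorem 1.1.

**1.3 Corollary.** *Every compact connected complex manifold of dimension $n\ge2$ contains a closed connected locally flat hypersurface with Stein complement.*

In higher dimensions there is a complete criterion.

**1.4 Theorem.** *Let $n\ge3$, and let a smooth closed connected hypersurface $M$ divide $X$ into compact domains $X_-$ and $X_+$. The following are equivalent.*

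(a) *Both pairs $(X_\pm,M)$ are $(n-1)$-connected.*

(b) *There is a homeomorphism $\Psi$ of $X$, isotopic to the identity, such that $X\setminus\Psi(M)$ is Stein.*

*When these conditions hold, $\Psi$ can be chosen to be a diffeomorphism off $M$.*

*Remark.* Shcherbina [Sh] proved that a continuous graph of real codimension one in $\mathbb C^2$ which is pseudoconvex from both sides is foliated by complex curves. The sphere in Corollary 1.2 has no such foliation. Indeed, the topological version of Novikov's theorem [So] would give a compact leaf, and a compact complex curve in $\mathbb{CP}^2$ cannot lie in a set with trivial second homology. Thus Shcherbina's theorem does not extend to locally flat hypersurfaces, and our example is not a lamination.

*Problem.* Can the sphere in Corollary 1.2 be parametrized by a Hölder map with Hölder inverse?

## 2. Stein domains built from small handles.

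A *domain* is a compact smooth submanifold of codimension zero, possibly disconnected or empty. Corners are rounded without mention. All diffeomorphisms of $X$ will be isotopic to the identity. One is *supported in* an open set $O$ if the isotopy has compact support in $O$. Diameters refer to an arbitrary fixed metric which induces the topology of $X$.

A *Stein domain* is a domain $W=\{\rho\le0\}$, where $\rho$ is strongly plurisubharmonic near $W$ and $0$ is a regular value. A Stein domain $W'$ *extends* $W$ if $W\subset W'$ and $\operatorname{int}W$ is Runge in $\operatorname{int}W'$. This relation is transitive.

By Theorem I in the Appendix, a handle of index at most $n$ attached to $W$ can be made Stein by a diffeomorphism supported near the handle. The only exception concerns 2-handles when $n=2$, and we treat these first.

Let $n=2$, and let $H\cong D^2\times D^2$ be attached to $W$ along $S^1\times D^2$. We call $D^2\times S^1$ the *belt* of $H$. If the attaching circle $\gamma$ is Legendrian, the oriented core of $H$ is totally real near $\gamma$. The algebraic numbers of its positive and negative complex points are then given by the relative form of the index formulas in [F, Sect. 1]:
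$$I_\pm=\tfrac12(1+e\pm c).\tag{2.1}$$
Here $e$ is the framing of $H$ minus the contact framing. The number $c$ is, up to sign, the rotation number of $\gamma$ in a trivialization of $TX$ over $H$.

Take the connected sum of the core with $g\ge1$ small standard tori, or with $g$ Weinstein spheres (each of which adds one positive double point). We call a regular neighborhood $T$ of the resulting surface a *torus block* or a *kinky block*, respectively. We need the following standard facts; see [FQ], [GS, Ch. 6] and [Go2, Sect. 2].

(i) One can place $T$ in $H$, with the same attaching region, so that $H$ is obtained from $T$ by attaching $2g$ (resp. $g$) disjoint 2-handles. These are called the *caps*.

(ii) For a torus block, the belts of the caps lie in the belt of $H$. They form a tubular neighborhood of the Bing doubles of $g$ parallel copies of its central circle.

(iii) The attaching circle is contractible in a kinky block.

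The next lemma is the counterpart for handles of the connected sum constructions in [F, Sects. 3 and 4]. The argument is that of [Go1, Go2].

**2.1 Lemma.** *Let $n=2$, let $H$ be a 2-handle attached to a Stein domain $W$, and let $O$ be a neighborhood of $H$. For a block $T\subset H$ of either kind with $g$ sufficiently large, there is a diffeomorphism $\psi$ supported in $O$ such that $\psi(W\cup T)$ is a Stein domain extending $W$.*

*Proof.* We may assume that $O$ is a ball and, after a small isotopy preserving $W$, that $\gamma$ is Legendrian. Let $g\ge\max\{I_+,I_-,1\}$.

Up to an isotopy supported in $O$, the domain $W\cup T$ is obtained from $W$ as follows. One attaches $2g$ (resp. $g$) 1-handles in a small ball near $\gamma$, and then one 2-handle along $\gamma\#\beta_1\#\cdots\#\beta_g$. In the torus case $\beta_i$ is the Borromean knot in $\#^2(S^1\times S^2)$, and in the kinky case it is the positive Whitehead knot in $S^1\times S^2$. The framing is the sum of the framing of $H$ and the zero framings of the null-homologous knots $\beta_i$.

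Make the 1-handles Stein by Theorem I. The new summands of the boundary carry the standard tight contact structure, in which $\beta_i$ has a Legendrian representative with Thurston–Bennequin invariant $1$ and rotation number $0$ [Go1]. A Legendrian connected sum with $\beta_i$ raises the contact framing by two and preserves the rotation number. By (2.1), it lowers both indices by one. The new 2-handle therefore has $I_\pm\le0$, and Theorem I applies to it. ∎

**Definition.** A domain $Z\subset X$ is *almost Stein with base $W$* if $W$ is a Stein domain and $Z$ is obtained from $W$ by attaching finitely many pairwise disjoint 2-handles, called the *handles of $Z$*. When $n\ge3$ we require $Z=W$. A *layer* is a finite family of pairwise disjoint handles of index at most $n$.

**2.2 Lemma.** *For every $l\ge1$ there is a constant $C_l$ with the following property. Let $Z$ be almost Stein with base $W$, and let $Z'\subset X$ be obtained from $Z$ by attaching $l$ successive layers. Assume that the handles of $Z$ and those in the layers have diameter less than $\theta$. Let $O$ be a neighborhood of $\overline{Z'\setminus W}$.*

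*Then there is a diffeomorphism $\chi$, supported in $O$ and moving points by less than $C_l\theta$, such that $\chi(Z')$ is almost Stein, its base extends $W$, and its handles have diameter less than $C_l\theta$.*

*Proof.* Let $l=1$. We first arrange that the new handles miss the handles of $Z$, which is an issue only if $n=2$. Their attaching spheres have dimension at most one. After a small perturbation in the three-manifold $\partial Z$, they miss the central circles of the belts. Compress the new handles toward their cores until their attaching regions miss these circles too, and push the attaching regions radially out of the belts.

Both moves are realized by diffeomorphisms of $X$ which preserve $Z$. Each is supported in a union of disjoint open subsets of $O$ of diameter less than $\theta$. Afterwards all handles, old and new, are pairwise disjoint, are attached to $W$, and have diameter less than $5\theta$.

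Choose disjoint neighborhoods of these handles in $O$, of diameter less than $5\theta$. Apply Theorem I in them, to all handles if $n\ge3$ and to those of index at most one if $n=2$. The remaining 2-handles are the handles of $\chi(Z')$.

For general $l$, treat the layers one at a time, carrying the later layers along by the diffeomorphisms already constructed. Each step multiplies the bound on the diameters by an absolute constant. ∎

## 3. Folding a wall.

Let $M$ be as in Theorem 1.1. Fix a smooth embedding $M\subset\mathbb R^N$ and measure distances in $M$ by the Euclidean norm.

**Definition.** A *wall* $(h,W)$ consists of a smooth embedding $h\colon M\times[-1,1]\to X$ together with an almost Stein structure, with base $W$, on
$$Z=X\setminus h(M\times(-1,1)).$$
Its *fibers* are the arcs $h(\{m\}\times[-1,1])$. Its *mesh* is the largest diameter of a fiber or a handle of $Z$. The belt of each handle lies in $h(M\times\{-1\})$ or in $h(M\times\{1\})$, and we use $h$ to regard it as a subset of $M$.

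Note that $X\setminus\operatorname{int}W$ is the union of the fibers and the handles. The following is the main step of the construction.

**3.1 Proposition.** *Let $(h,W)$ be a wall of mesh less than $\epsilon$, and let $\epsilon'>0$. There exist a wall $(h',W')$ and a diffeomorphism $\Theta$ of $X$ with the following properties.*

(a) *The mesh of $(h',W')$ is less than $\epsilon'$, and so are the diameters of its belts in $M$.*

(b) *$W'$ extends $W$, and $W\subset\operatorname{int}W'$.*

(c) *$\Theta$ is supported in $X\setminus W$, moves points by less than $5\epsilon$, and satisfies $\Theta(h(m,0))=h'(m,0)$ for $m\in M$.*

(d) *If $H$ is a handle of $(h,W)$, every loop in its attaching region is contractible in $W'$ within distance $2\epsilon$ of $H$.*

(e) *If $n\ge3$, the set $\Theta^{-1}(X\setminus\operatorname{int}W')$ lies in any prescribed neighborhood of $h(M\times\{0\})$.*

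*Proof.* Let $\theta>0$ be small. The letter $C$ denotes constants which depend only on $n$. We modify the wall several times, and keep writing $h$ and $Z$ for its current embedding and almost Stein domain. The letter $W$ always denotes the original base.

First move the wall by a diffeomorphism which is close to the identity, is supported near $\partial W$, and takes $W=\{\rho\le0\}$ to $W^0=\{\rho\le c\}$ for a small $c>0$. This does not change $h(\cdot,0)$, and the mesh remains less than $\epsilon$. This diffeomorphism will not be a factor of $\Theta$. All later bases will extend $W^0$. This gives (b), and it allows us to support all later diffeomorphisms in $X\setminus W$.

*Step 1: Small handles.* This step is void if $n\ge3$. Choose disjoint neighborhoods $O_i\subset X\setminus W$ of the handles, each of diameter less than $\epsilon$. In each handle choose a kinky block, and add it to the base by Lemma 2.1, working inside $O_i$.

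A loop in the attaching region of an original handle $H$ is homotopic in $W^0$, by a very short homotopy, to a loop in the attaching region of the block. By (iii) it bounds a singular disc close to $H$ in the union of $W^0$ and the block. The diffeomorphism of Lemma 2.1 fixes the loop, which lies in $W$, and moves the disc by less than $\epsilon$ into the new base. Since the base only grows from now on, (d) follows.

The handles of the wall are now the images of the caps. By a diffeomorphism supported in $\bigcup O_i$, replace them by thin neighborhoods of their cores. Fine cell decompositions of the cores divide these neighborhoods into three layers of handles of diameter less than $\theta/C_3$. Apply Lemma 2.2 to the current base and these layers, with support in $\bigcup O_i$.

Let $\psi_1$ be the composition of the diffeomorphisms used in this step. It preserves each $O_i$, so it moves points by less than $\epsilon$. The wall transported by $\psi_1$ has handles of diameter less than $\theta$ and fibers of diameter less than $3\epsilon$.

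*Step 2: Short fibers.* Choose a small $\eta>0$ such that $h$ takes sets of diameter at most $10\eta$ to sets of diameter less than $\theta$. Consider the handle decomposition of $M$ associated with a fine smooth triangulation. The handles of index at most $n-1$ form a domain $M_-$. Since $\dim M=2n-1$, the remaining handles, turned upside down, also have index at most $n-1$. Shrink their union slightly to a domain $M_+$, so that
$$M=M_-\cup(S\times[0,1])\cup M_+,\qquad S=\partial M_-.$$
We may assume that all handles of $M_\pm$ and all arcs $\{y\}\times[0,1]$ have diameter less than $\eta$. Put
$$F_-=M_-\times[-1,1-\eta],\qquad F_+=M_+\times[-1+\eta,1],$$
and let $Z'=Z\cup h(F_-\cup F_+)$. Thus the two sides of the wall grow into it like interlocking combs.

Divide $[-1,1-\eta]$ into an even number of intervals of length less than $\eta$. Regard them alternately as 1-handles and 0-handles, beginning with a 1-handle at $-1$. This is a handle decomposition of the interval relative to $-1$. Its product with the decomposition of $M_-$ decomposes $F_-$, relative to $M_-\times\{-1\}$, into handles of index at most $(n-1)+1=n$. Grouping them according to the indices of the two factors gives $2n$ layers. Treat $F_+$ in the same way, starting from $M_+\times\{1\}$. We conclude that $Z'$ is obtained from $Z$ by attaching $2n$ layers of handles of diameter less than $\theta$.

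The closure of $X\setminus Z'$ is $h(R)$, where
$$R=\bigl(M_-\times[1-\eta,1]\bigr)\cup\bigl(S\times[0,1]\times[-1,1]\bigr)\cup\bigl(M_+\times[-1,-1+\eta]\bigr).$$
Choose a smooth function $u\colon M\to(-1,1)$ which equals $1-\eta/2$ on $M_-$, equals $-1+\eta/2$ on $M_+$, and is a decreasing function of the collar coordinate in between. Its graph lies in the interior of $R$.

Over a slightly larger collar of $S$, the set $R$ is the product of $S$ with a narrow planar band having two right-angled bends. Elsewhere it is a union of vertical segments of length $\eta$. Filling the band with short arcs across it gives, after rounding corners, a diffeomorphism
$$\lambda\colon M\times[-1,1]\to R,\qquad \lambda(m,0)=(m,u(m)),$$
for which every arc $\lambda(\{m\}\times[-1,1])$ has diameter at most $10\eta$. Hence $h\circ\lambda$ has fibers of diameter less than $\theta$.

Sliding along the fibers of $h$ gives a diffeomorphism $\Phi$, supported in $h(M\times(-1,1))$, such that $\Phi(h(m,0))=h(m,u(m))$. It moves points by less than $3\epsilon$.

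Apply Lemma 2.2 to $Z\subset Z'$ and denote the resulting diffeomorphism by $\psi_2$. It moves points by less than $C\theta$. Replacing $h$ by $\psi_2\circ h\circ\lambda$ and $Z$ by $\psi_2(Z')$, we obtain a wall of mesh less than $C\theta$.

*Step 3: Small belts.* This step is void if $n\ge3$. The handles are now small in $X$, but their belts need not be small in $M$. Choose disjoint neighborhoods of the handles of diameter less than $C\theta$. Inside them apply Lemma 2.1 with torus blocks, first to the handles, then to the images of their caps, and so on.

After $s$ rounds we have a diffeomorphism $\varphi_s$ supported in the chosen neighborhoods. The domain $\varphi_s(Z)$ is almost Stein, and its handles are the images of the caps of generation $s$. For every $s$, the map $\varphi_s$ moves points by less than $C\theta$.

By (ii), the belts of the successive generations form a ramified Bing sequence in the belt $B\subset M$ of each handle of $Z$. The belts on a given side $t=\pm1$ are pairwise disjoint. Theorem II therefore gives an $s$ and two isotopies of $M$, one for each side and supported in the belts of that side, after which all belts of generation $s$ have diameter less than $\epsilon'$. Combine them into a smooth family $\sigma_t$, $t\in[-1,1]$, which is the identity near $t=0$ and ends with the two shrinking maps at $t=\pm1$. Set $\psi_3=\varphi_s$ and
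$$h'(m,t)=\psi_3\bigl(h(\sigma_t^{-1}(m),t)\bigr).$$
Let $W'$ be the base of $\psi_3(Z)$. The belts of $(h',W')$ have diameter less than $\epsilon'$.

Every fiber over a belt $B$ ends on the corresponding handle, so $h(B\times[-1,1])$ has diameter less than $C\theta$. For each $m$ and $t$, the points $m$ and $\sigma_t^{-1}(m)$ coincide or lie in a common belt. Hence the mesh of $(h',W')$ is less than $C\theta$.

*Conclusion.* Put $\Theta=\psi_3\circ\psi_2\circ\Phi\circ\psi_1$. If $n\ge3$, we take $\psi_1=\psi_3=\mathrm{id}$ and let $(h',W')$ be the wall from Step 2. The map $\Theta$ carries the original middle level to $h'(\cdot,0)$ and moves points by less than $4\epsilon+C\theta$. This gives (a) and (c) for small $\theta$.

If $n\ge3$, the set $X\setminus\operatorname{int}W'$ is a tubular neighborhood of $h'(M\times\{0\})$ with fibers of diameter less than $C\theta$. Follow $\Theta$ by a diffeomorphism which fixes this middle level, slides points along slightly extended fibers, and expands a sufficiently thin tube onto the whole neighborhood. This gives (e) and preserves (c). ∎

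## 4. Passage to the limit.

*Proof of Theorem 1.1.* The complement of an open bicollar of $M$ is an $n$-handlebody. Lemma 2.2, with $Z=W=\emptyset$ and $\theta$ large, gives a diffeomorphism $\chi$ which turns the bicollar into a wall $(h_0,W_0)$. Fix a Riemannian distance $d$ on $X$, and choose $\epsilon_0$ larger than the mesh of this wall and the diameters of its belts.

Suppose that $(h_j,W_j)$ has been constructed, with $d$-mesh and belt diameters less than $\epsilon_j$. Write
$$f_j=h_j(\cdot,0),\qquad M_j=f_j(M),\qquad K_j=X\setminus\operatorname{int}W_j,$$
and let $Z_j$ be its almost Stein domain. Define $\pi_j(h_j(m,t))=m$. Extend $\pi_j$ continuously over each handle, with values in the convex hull of its belt, and then to a continuous map $X\to\mathbb R^N$. The wall has mesh less than $\epsilon_j$ also in the metric
$$d_j(x,y)=\max\{d(x,y),\,|\pi_j(x)-\pi_j(y)|\}.$$
Choose $0<\epsilon_{j+1}\le\epsilon_j/2$ so small that
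$$d(x,y)\le10\epsilon_{j+1}\ \Longrightarrow\ d_j(x,y)<\epsilon_j.\tag{4.1}$$
Proposition 3.1, applied with the metric $d_j$ and $\epsilon'=\epsilon_{j+1}$, gives the next wall and a diffeomorphism $\Theta_j$ with $f_{j+1}=\Theta_j\circ f_j$.

For $k>j$ put $\Psi_{jk}=\Theta_{k-1}\circ\cdots\circ\Theta_j$. This map fixes $W_j$ pointwise, preserves $K_j$, and takes $M_j$ to $M_k$. Since $\sum_{i>j}5\epsilon_i\le10\epsilon_{j+1}$, property (c) and (4.1) give
$$d_j(\Psi_{jk}(x),x)<6\epsilon_j,\qquad x\in X.\tag{4.2}$$

*The limit is an embedding.* By (4.2), the maps $f_j$ converge uniformly to a map $f$ with $d_j(f(m),f_j(m))\le6\epsilon_j$. In particular,
$$|\pi_j(f(m))-m|\le6\epsilon_j.$$
If $f(m)=f(m')$, then $|m-m'|\le12\epsilon_j$ for every $j$, so $m=m'$. Put $\Sigma=f(M)$.

*The complement is Stein.* The compact sets $K_j$ decrease, and $M_k\subset K_j$ for $k\ge j$. Thus $\Sigma\subset\bigcap K_j$. Conversely, every point of $K_j$ lies within $2\epsilon_j$ of $M_j$, and hence within $8\epsilon_j$ of $\Sigma$. Therefore
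$$X\setminus\Sigma=\bigcup_j\operatorname{int}W_j.$$
This is an increasing union of Stein manifolds, each Runge in the next, so it is Stein [St].

Each $Z_j$ has two components, one on each side of $M_j$. The same is true of $W_j$, because 2-handles do not join components. Since $\Theta_j$ fixes $W_j$ and takes $M_j$ to $M_{j+1}$, the components of $W_j$ lie in different components of $W_{j+1}$. Hence $X\setminus\Sigma$ has exactly two components.

*The limit is locally flat.* We verify the hypothesis of Theorem III at a point $x=f(m)$. Let $j$ be large, so that
$$D=\{m'\in M:|m'-m|\le15\epsilon_j\}$$
is a closed ball. Let $Q$ be the union of $h_j(D\times[-1,1])$ and those handles of $Z_j$ whose belts lie in the interior of $D$. Each of the two components of $Q\setminus M_j$ is obtained from a contractible set by gluing on balls along solid tori. It is therefore simply connected.

Consider a loop $\gamma$ which misses $\Sigma$ and lies in the neighborhood
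$$G_j=\{y\in X\setminus W_j:d_j(y,x)<\epsilon_j\}$$
of $x$. By compactness, $\gamma\subset\operatorname{int}W_k$ for some $k>j$. The loop $\Psi_{jk}^{-1}(\gamma)$ lies in $K_j\setminus M_j$, and (4.2) gives $|\pi_j-m|<13\epsilon_j$ along it. Any handle which it meets has its belt within $14\epsilon_j$ of $m$. Thus this loop lies in $Q\setminus M_j$, and $\gamma$ bounds a singular disc in $\Psi_{jk}(Q)\setminus M_k$. The disc lies within $14\epsilon_j$ of $f(D)$.

Push the disc along the fibers of $h_k$ into $Z_k$. This fixes $\gamma$ and moves points by less than $\epsilon_k$. If $n\ge3$, the disc now lies in $W_k\subset X\setminus\Sigma$.

If $n=2$, make the disc transverse to the cocores of the handles of $Z_k$, and push it radially away from them inside the handles. It then lies in $W_k$, except for finitely many subdiscs. Each of these is mapped into one handle, with its boundary in the attaching region. By (d), we can replace each such subdisc by a disc in $W_{k+1}$ lying within $2\epsilon_k$ of that handle.

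In both cases $\gamma$ contracts in $X\setminus\Sigma$ within distance $20\epsilon_j+\operatorname{diam}f(D)$ of $x$. This bound does not depend on $\gamma$, and it tends to zero as $j\to\infty$. Theorem III now shows that $\Sigma$ is locally flat. ∎

*Proof of Theorem 1.4.* Assume (a). Wall's theorem [W] says that an $r$-connected pair $(Y,\partial Y)$, with $Y$ a compact smooth manifold and $r\le\dim Y-4$, has a handle decomposition relative to $\partial Y$ with no handles of index at most $r$. It applies to $X_\pm$ with $r=n-1$, since $n\ge3$. Turning these decompositions upside down shows that $X_\pm$ are $n$-handlebodies.

Carry out the preceding construction and put $\Psi_j=\Theta_{j-1}\circ\cdots\circ\Theta_0\circ\chi$. By (e), we can arrange that $\Psi_j^{-1}(K_j)$ lies within distance $1/j$ of $M$. The maps $\Psi_j$ converge uniformly to a continuous surjection $\Psi$ which equals $f$ on $M$.

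A compact subset of $X\setminus M$ is mapped into $\operatorname{int}W_j$ by $\Psi_j$ for large $j$, and from then on the sequence is stationary on it. Hence $\Psi$ is an injective local diffeomorphism of $X\setminus M$ into $X\setminus\Sigma$. It follows that $\Psi$ is a homeomorphism of $X$. It is isotopic to the identity because all $\Psi_j$ are, and the homeomorphism group of $X$ is locally contractible [EK].

Conversely, assume (b). Let $Y=\Psi(\operatorname{int}X_\pm)$, and let $V\subset Y$ be the image of the interior of a collar of $M$. Choose a regular sublevel set $L\supset Y\setminus V$ of a strongly plurisubharmonic Morse exhaustion of $Y$. Its spine has dimension at most $n$.

Consider a map $(D^k,\partial D^k)\to(Y,V)$ with $k\le n-1$. Push its boundary out of $L$ along the collar. By general position the disc misses the spine, and the gradient flow then carries it out of $L$ and so into $V$. Thus $(Y,V)$ is $(n-1)$-connected, which proves (a). ∎

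## Appendix: Results used from the literature.

We state the three main external results in the form in which they were applied.

**Theorem I** (Eliashberg [E]; see [CE, Chs. 7 and 8] and [FS]). *Let $W$ be a Stein domain in a complex manifold $X$ of dimension $n\ge2$. Let $H\subset X$ be a handle of index $k\le n$ attached to $W$, and let $O$ be a neighborhood of $H$. If $n=k=2$, assume that the attaching circle is Legendrian and that the core satisfies $I_\pm\le0$. Then there is a diffeomorphism $\psi$ supported in $O$ such that $\psi(W\cup H)$ is a Stein domain extending $W$.*

We recall why the construction is local and gives a Runge pair. A $\mathcal C^0$-small isotopy makes the core $\Delta$ totally real and attached along an isotropic sphere. When $n=k=2$, one first adds zigzags to the attaching circle, each of which raises $I_+$ or $I_-$ by one, until both indices vanish. One then cancels the complex points in pairs as in [F, Sect. 2].

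The set $W\cup\Delta$ then lies in the interior of a Stein domain $\widetilde W$, and $W$ is a sublevel set of a strongly plurisubharmonic defining function for $\widetilde W$. Eliashberg's handle model (see also [FK]) gives a strongly pseudoconvex domain $W'\subset\operatorname{int}\widetilde W$ consisting of $W$ and an arbitrarily thin handle around $\Delta$. Since $\operatorname{int}W$ is Runge in $\operatorname{int}\widetilde W$, it is Runge in $\operatorname{int}W'$. Uniqueness of tubular neighborhoods provides $\psi$.

A *ramified Bing sequence* in a solid torus $B_0$ is a sequence $B_0\supset B_1\supset\cdots$ of finite unions of disjoint solid tori with the following property. In each component of $B_s$, the set $B_{s+1}$ is a tubular neighborhood of the Bing doubles of finitely many parallel copies of the central circle.

**Theorem II** (Bing [B]; for ramification see [AS] and [FQ, Ch. 4]). *Given a ramified Bing sequence, a metric inducing the topology of $B_0$, and $\epsilon>0$, there are an integer $s$ and a smooth isotopy supported in $\operatorname{int}B_0$ after which all components of $B_s$ have diameter less than $\epsilon$.*

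**Theorem III** (Černavskii and Daverman for $p\ge5$, see [D]; Freedman and Quinn [FQ, Sect. 9.3] for $p=4$). *Let $\Sigma$ be a closed $(p-1)$-manifold topologically embedded in a $p$-manifold, where $p\ge4$. Suppose that every neighborhood $G$ of every point $x\in\Sigma$ contains a neighborhood $G'$ of $x$ such that all loops in $G'\setminus\Sigma$ are contractible in $G\setminus\Sigma$. Then $\Sigma$ is locally flat.*

Theorem III is used only for local flatness. The construction of a topologically embedded three-sphere in $\mathbb{CP}^2$ with Stein complement does not depend on Freedman's disc embedding theorem.
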